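\documentclass[a4paper]{article}

\usepackage{amsthm,amsmath,amssymb}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\usepackage{cleveref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\tri}{\mathcal{T}}
\newcommand{\torus}{\mathcal{S}}
\newcommand{\Efamily}{\mathcal{E}}
\newcommand{\Kfamily}{\mathcal{K}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\SW}{\mathrm{SW}}
\DeclareMathOperator{\lcm}{lcm}

\begin{document}

\title{Small Triangulations of Exotic $4$-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to a universal constant factor, how many pentachora are needed to triangulate a relatively minimal, non-rational elliptic surface of positive Euler characteristic. The answer is $\beta_2+\log(p_1\cdots p_k)$, where $\beta_2$ is the second Betti number and the $p_i$ are the multiplicities of the multiple fibres. The same formula gives the size of a smallest Kirby diagram. We also show that the number of simply connected smooth $4$-manifolds with a Kirby diagram of size at most $m$ is $2^{\Theta(m)}$, even within a single homeomorphism type.
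\end{abstract}

\section{Introduction}

A closed smooth $4$-manifold $M$ can be described by a finite amount of data, and the least amount that suffices is a basic invariant of $M$. We consider two versions of it. The \emph{complexity} $c(M)$ is the least number of pentachora in a generalised triangulation of $M$. The \emph{Kirby complexity} $\kappa(M)$ is the least size of a Kirby diagram of $M$, where size counts crossings and components. Only finitely many manifolds lie below any given bound, whereas one topological $4$-manifold may carry infinitely many smooth structures. Both invariants must therefore depend on the smooth structure, but this argument does not say how.

In dimension three, the dependence of complexity on the natural parameters is understood for several families. Jaco, Rubinstein and Tillmann \cite{JRT} show that the lens space $L(2n,1)$, $n\ge2$, has complexity $2n-3$. Lackenby and Purcell \cite{LP} determine the complexity of all elliptic and sol $3$-manifolds up to a universal factor, in terms of continued fractions.

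In dimension four, the known results concern standard smooth structures. Spreer and Tobin \cite{ST} triangulate every connected sum of copies of $\pm\CP^2$ and $S^2\times S^2$ with $2\beta_2+2$ pentachora. They also prove $c(M)\ge(6\beta_2(M)-4)/5$ for all simply connected $M$ \cite{STvertex}, a bound that only sees the homeomorphism type. Burke, Burton and Spreer \cite{BBS} report that they know of no triangulations of a closed exotic pair other than connected sums of standard manifolds.

Finally, there is the problem of counting smooth structures of bounded complexity, which has been studied for Kirby diagrams. Martelli showed that diagrams of size at most $m$ produce a quadratic number of simply connected homeomorphism types, see \cite{Auckly}. Auckly \cite{Auckly} showed that they produce at least $m^{a\sqrt[3]{m}}$ diffeomorphism types, for some $a>0$. This is the best earlier bound we know of, and it leaves open whether the growth is exponential.

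\medskip

In this article we determine the order of both invariants for the classical source of exotic smooth structures, and we show that the growth is exponential.

\begin{theorem}
\label{thm:elliptic}
There is a constant $C$ with the following property. Let $X$ be a relatively minimal, non-rational elliptic surface of positive Euler characteristic, whose multiple fibres have multiplicities $p_1,\dots,p_k$. Put $N=\beta_2(X)+\log_2(p_1\cdots p_k)$. Then
\[
N/C\le c(X)\le CN\qquad\text{and}\qquad N/C\le\kappa(X)\le CN .
\]
For the surface $X_p$ obtained from the K3 surface by one logarithmic transformation of multiplicity $p$, we have, as $p\to\infty$,
\[
\bigl(\tfrac16-o(1)\bigr)\log_2p\;\le\;c(X_p)\;\le\;9\log_2p+O(1).
\]
\end{theorem}

The excluded rational surfaces are diffeomorphic to $\CP^2\#9\overline{\CP^2}$, which is covered by \cite{ST}. As far as we know, \Cref{thm:elliptic} is the first determination of the order of $c$ or $\kappa$ on an infinite family of homeomorphic $4$-manifolds.

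\begin{theorem}
\label{thm:count}
The number of closed simply connected smooth $4$-manifolds with $\kappa\le m$ is $2^{\Theta(m)}$.

More precisely, let $M$ be $\CP^2\#9\overline{\CP^2}$, or any manifold satisfying the hypotheses of \Cref{thm:FS} with non-zero Seiberg--Witten invariant, such as the K3 surface. There is $a>1$ such that, for all large $m$, the following hold for smooth manifolds homeomorphic to $M$, counted up to diffeomorphism:
\begin{enumerate}[label=(\alph*)]
\item at least $a^m$ and at most $48^m$ of them have $\kappa\le m$;
\item at least $a^m$ of them have $c\le m$.
\end{enumerate}
For the K3 surface, the number in (b) is at least $2^{m/9-O(1)}$.
\end{theorem}

We draw $1$-handles as dotted circles. Auckly draws them as pairs of discs, and counts discs, strands and crossings. The lower bound in (a) holds for his measure as well. We do not prove an exponential upper bound when discs may be paired arbitrarily, nor for triangulations.

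\medskip

Our upper bounds use the main idea of Spreer and Tobin \cite{ST}. One strings together units from a finite list along copies of one small triangulated $3$-manifold, so that identifying infinitely many PL types reduces to a local statement about each unit. Their interface is a one-tetrahedron $3$-sphere, and their chains form connected sums. Ours is a six-tetrahedron $3$-torus, and our chains perform torus surgeries.

Several other ingredients are borrowed. Layering is due to Jaco and Rubinstein \cite{JR}, and the moves on superbases are those of Selling reduction \cite{CS}. The short words in $\mathrm{SL}_3(\ZZ)$ are an instance of a phenomenon found by Lubotzky, Mozes and Raghunathan \cite{LMR}, in the Fibonacci form used by Riley \cite{Riley}. Our passage from triangulations to Kirby diagrams is modelled on the one for shadows, see \cite{CT}. The lower bounds combine the torsion estimate of Matveev and Pervova \cite{MP} with the adjunction inequality, which is a standard tool for telling logarithmic transformations apart, see for instance \cite{Yasui}.

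\medskip

\Cref{sec:background} collects the results we quote, and \Cref{sec:setup} prepares the tools for the construction. We build our triangulations in \Cref{sec:families} and determine their PL types in \Cref{sec:types}. \Cref{sec:lower} contains the lower bounds and the proof of \Cref{thm:elliptic}. \Cref{thm:count} is proved in \Cref{sec:count}.

\section{Background}
\label{sec:background}

\subsection{4-Manifolds}

All $4$-manifolds are compact, connected, oriented and smooth. In this dimension the smooth and the piecewise linear (PL) classifications agree, and we pass freely between them. Our general reference is \cite{GS}.

Let $T^2\times D^2$ be a neighbourhood of a regular fibre in a torus fibration. A \emph{logarithmic transformation} removes this neighbourhood and glues in a new copy of $T^2\times D^2$ by a diffeomorphism of the boundary. The meridian of the new copy then projects to $\partial D^2$ with some degree $\pm p$, and $p\ge0$ is the \emph{multiplicity}.

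Let $X$ be a relatively minimal elliptic surface with Euler characteristic $12n>0$, base of genus $g$, and multiple fibres of multiplicities $p_1,\dots,p_k\ge2$. We write
\[
P=\prod_ip_i,\qquad L=\lcm(p_1,\dots,p_k),\qquad \delta=2g-2+n+\sum_i\Bigl(1-\frac1{p_i}\Bigr),
\]
with $P=L=1$ if $k=0$. As usual, $E(1)=\CP^2\#9\overline{\CP^2}$ with its elliptic fibration.

\begin{theorem}[see {\cite[Section 8.3]{GS}} and \cite{BHPV,FM,Gompf}]
\label{thm:facts}
Every choice of data $(n,g;p_1,\dots,p_k)$ occurs, and the following hold.
\begin{enumerate}[label=(\alph*)]
\item Form the fibre sum of $n$ copies of $E(1)$ with the trivial torus bundle over a surface of genus $g$. Perform logarithmic transformations of multiplicities $p_1,\dots,p_k$ on distinct regular fibres. For any gluing maps with these multiplicities, the result is diffeomorphic to $X$. We denote it by $E(n,g;p_1,\dots,p_k)$.
\item $X$ is K\"ahler, $\beta_2=12n+4g-2$ and $b^+=2n+2g-1$. The torsion subgroup of $H_1(X;\ZZ)$ has order $P/L$.
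\item The class $F$ of a regular fibre is divisible by each $p_i$, and the canonical class is $K=\delta F$ over $\QQ$. The surface is rational if and only if $\delta<0$.
\end{enumerate}
\end{theorem}

From the formula for $\delta$ we see that $\delta=0$ only for the data $(2,0;)$ and $(1,0;2,2)$. Every other non-rational surface has $\delta\ge1/6$.

\begin{theorem}[see {\cite[Section 3.3]{GS}} and \cite{FM}]
\label{thm:distinct}
As $p\ge3$ runs through the odd integers, the manifolds $X_p=E(2,0;p)$ are pairwise non-diffeomorphic and homeomorphic to the K3 surface. The manifolds $E(1,0;2,p)$ are pairwise non-diffeomorphic and homeomorphic to $\CP^2\#9\overline{\CP^2}$.
\end{theorem}

\begin{theorem}[Adjunction inequality]
\label{thm:adjunction}
Let $X$ be a closed K\"ahler surface with K\"ahler class $\omega$ and canonical class $K$. Let $\Sigma\subset X$ be a smoothly embedded, closed, connected, oriented surface of positive genus.
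\begin{enumerate}[label=(\alph*)]
\item If $b^+(X)>1$, then $-\chi(\Sigma)\ge\Sigma\cdot\Sigma+|K\cdot\Sigma|$.
\item If $b^+(X)=1$, $\Sigma\cdot\Sigma>0$ and $\omega\cdot\Sigma>0$, then $-\chi(\Sigma)\ge\Sigma\cdot\Sigma+K\cdot\Sigma$.
\end{enumerate}
\end{theorem}

Part (a) is due to Kronheimer and Mrowka \cite{KM} and to Morgan, Szab\'o and Taubes \cite{MST} for non-negative self-intersection, and to Ozsv\'ath and Szab\'o \cite{OS} in general. It applies because $X$ has simple type and $K$ is a basic class. Part (b) is due to Li and Liu \cite{LL}.

\begin{theorem}[Fintushel and Stern \cite{FS}]
\label{thm:FS}
Let $M$ be closed and simply connected with $b^+>1$. Let $T\subset M$ be a regular fibre of a cusp neighbourhood, with $M\setminus T$ simply connected. For a knot $J\subset S^3$, put
\[
M_J=(M\setminus\nu T)\cup\bigl(S^1\times(S^3\setminus\nu J)\bigr),
\]
where the longitude of $J$ is glued to the meridian of $T$. Then $M_J$ is homeomorphic to $M$, and $\SW_{M_J}=\SW_M\cdot\Delta_J(t)$ in the group ring of $H_2(M;\ZZ)$. Here $\Delta_J$ is the symmetrised Alexander polynomial and $t$ is the group element $2[T]$.
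\end{theorem}

\subsection{Triangulations}

A \emph{(generalised) triangulation} of a $4$-manifold $M$ consists of finitely many $4$-simplices, or \emph{pentachora}, together with affine gluings between pairs of their tetrahedra. We require that no face is identified with itself by a non-trivial map, and that the quotient is PL-homeomorphic to $M$. Two tetrahedra of one pentachoron may be glued to each other. The unglued tetrahedra triangulate $\partial M$.

The \emph{dual graph} has one node per pentachoron and one arc per gluing. A triangulation of a closed manifold with $f$ pentachora has at most $10f$ triangles, and its dual graph has $5f/2$ arcs.

\subsection{Kirby Diagrams}

A \emph{Kirby diagram} is a link diagram in which some components, forming an unlink, are dotted. The dotted components stand for $1$-handles. The others are attaching circles of $2$-handles and carry the blackboard framing, so large framings cost crossings. It is a diagram \emph{of} the closed manifold $M$ if $M$ arises by adding $3$-handles and a $4$-handle. In this case it determines $M$ \cite[Section 4.4]{GS}. Its \emph{size} is the number of crossings plus the number of components.

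The \emph{incidence matrix} $I$ of an oriented diagram has a row for each dotted component and a column for each undotted one. Its entries are the linking numbers. The cokernel of $I$ is $H_1(M;\ZZ)$, and $\ker I$ maps onto $H_2(M;\ZZ)$. Intersection numbers are computed on $\ker I$ by the linking matrix of the undotted components. For a diagram of size $m$, the absolute values of the entries of this matrix sum to at most $m$. Hence
\begin{equation}
\label{eq:intersection}
|a\cdot a'|\le m\,\|a\|_\infty\|a'\|_\infty\qquad\text{for }a,a'\in\ker I .
\end{equation}

\begin{lemma}
\label{lem:diagrams}
For $m\ge1$, at most $48^m$ closed $4$-manifolds have $\kappa\le m$.
\end{lemma}

\begin{proof}
There are at most $12^j$ connected $4$-valent planar maps with $j$ vertices \cite{Tutte}. After choosing crossings and dots, we find at most $\sum_{j<s}24^j2^{s-j}\le24^s$ connected diagrams of size $s$. A general diagram represents the split union of its connected pieces. There are $2^{s-1}$ ways to write $s$ as an ordered sum of positive integers, so the total is at most $1+\sum_{s=1}^m2^{s-1}24^s\le48^m$.
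\end{proof}

\section{Setup}
\label{sec:setup}

\subsection{Flips on the 3-Torus}

Let $T^3=\RR^3/\ZZ^3$. A \emph{superbase} is a quadruple $b=(b_0,b_1,b_2,b_3)$ with sum zero such that $b_1,b_2,b_3$ is a basis of $\ZZ^3$. Each of the six cyclic orders $(hijl)$ of the indices gives a tetrahedron with vertices
\[
0,\quad b_h,\quad b_h+b_i,\quad b_h+b_i+b_j ,
\]
which is well defined up to translation by $\ZZ^3$. These six tetrahedra form the usual subdivision of the cube spanned by $b_1,b_2,b_3$. They give a one-vertex triangulation $\torus(b)$ of $T^3$, which does not depend on the order of the $b_i$.

For $A\in\mathrm{SL}_3(\ZZ)$, let $\torus(A)$ be the triangulation for which $b_1,b_2,b_3$ are the columns of $A$. Let $\torus$ be the one given by the identity matrix. The linear map $A$ carries $\torus$ onto $\torus(A)$.

An octahedron can be divided into four tetrahedra around any of its three diagonals. Replacing one such subdivision by another is called a \emph{flip}.

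\begin{lemma}
\label{lem:flip}
Let $b'=(-b_0,\,b_1,\,b_2+b_0,\,b_3+b_0)$. Then $\torus(b')$ is obtained from $\torus(b)$ by a flip on four distinct tetrahedra.
\end{lemma}

\begin{proof}
Let $O$ be the octahedron whose pairs of opposite vertices are
\[
\{0,\,b_0+b_1\},\qquad\{b_0,\,b_1\},\qquad\{-b_2,\,-b_3\}.
\]
The four cyclic orders in which $0$ and $1$ are adjacent give the subdivision of $O$ around its first diagonal. The corresponding octahedron for $b'$, translated by $b_0$, has the same three pairs with the first two exchanged. So these four tetrahedra of $\torus(b')$ subdivide $O$ around its second diagonal.

The order $(0213)$ gives the vertices $0,\,b_0,\,b_0+b_2,\,-b_3$ for $b$. For $b'$ it gives $0,\,-b_0,\,b_2,\,-b_3-b_0$, which is a translate of the same set. The order $(0312)$ is symmetric.
\end{proof}

An \emph{elementary matrix} is one that adds one coordinate to another.

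\begin{lemma}
\label{lem:twoflips}
If $A\in\mathrm{SL}_3(\ZZ)$ and $E$ is an elementary matrix or the inverse of one, then two flips transform $\torus(A)$ into $\torus(AE)$.
\end{lemma}

\begin{proof}
Flips are reversible, so we may assume that $E$ is elementary. Name the columns of $A$ so that $AE$ replaces $v_1$ by $v_1+v_3$ and keeps $v_2$ and $v_3$. Put $v_0=-v_1-v_2-v_3$. Applying \Cref{lem:flip} twice, with a reordering in between, gives
\begin{align*}
(v_3,\,v_0,\,v_1,\,v_2)&\longmapsto(-v_3,\,v_0,\,v_1+v_3,\,v_2+v_3),\\
(-v_3,\,v_1+v_3,\,v_0,\,v_2+v_3)&\longmapsto(v_3,\,v_1+v_3,\,v_0-v_3,\,v_2).
\end{align*}
The last quadruple is a superbase for $\torus(AE)$.
\end{proof}

The next lemma is the source of the logarithm. Two coordinates generate Fibonacci numbers, and the third adds up a selection of them. This has no analogue on the $2$-torus, where producing the vector $(1,p)$ takes a number of steps linear in $p$.

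\begin{lemma}
\label{lem:words}
Let $p\ge1$ and $e_1=(1,0,0)$.
\begin{enumerate}[label=(\alph*)]
\item There is a product $A_p$ of at most $2+2.2\log_2p$ elementary matrices such that the third coordinate of $A_pe_1$ is $p$.
\item There is a product $A'_p$ of at most $3+4\log_2p$ elementary matrices and their inverses such that $A'_pe_1=(1,0,p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F_1=F_2=1$, $F_3=2,\dots$ be the Fibonacci numbers. The greedy algorithm writes $p=\sum_{j\in Z}F_j$, where $Z\subset\{2,\dots,s\}$ contains $s$ and contains no two consecutive integers. Thus $|Z|\le s/2$. Let $\varphi$ be the golden ratio. From $\varphi^{s-2}\le F_s\le p$ we get $s\le2+1.45\log_2p$.

Start with $(x,y,z)=(1,0,0)$ and let $j$ run from $2$ to $s$. Add $x$ to $y$ if $j$ is even, and add $y$ to $x$ if $j$ is odd. The coordinate just changed now equals $F_j$. If $j\in Z$, add it to $z$. At the end $z=p$, and we have used at most $3s/2-1$ elementary matrices. This proves (a).

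For (b), continue by undoing the $s-1$ operations on $x$ and $y$. The total is then at most $5s/2-2$.
\end{proof}

\subsection{From Triangulations to Kirby Diagrams}

\begin{lemma}
\label{lem:kirby}
There is a constant $C_0$ with the following property. Let $\tri$ be a triangulation of a closed $4$-manifold $M$ with $f$ pentachora, and suppose that its dual graph $\Gamma$ is drawn in the plane with $x$ crossings. Then $M$ has a Kirby diagram of size at most $C_0(f+x)$. This diagram has $3f/2+1$ dotted components, each of which is a small circle around four parallel strands.
\end{lemma}

\begin{proof}
We use the handle decomposition dual to $\tri$. Its $0$-, $1$- and $2$-handles correspond to the pentachora, tetrahedra and triangles. The remaining handles can be reduced to $3$-handles and one $4$-handle by cancellation.

Choose a vertex of each triangle. The direction towards this vertex gives the framing of the corresponding $2$-handle, and we record the framed attaching circle as an annulus. The boundary of each $0$-handle then contains five feet of $1$-handles, joined by ten bands, and four bands run along each $1$-handle. Only finitely many local configurations of this kind exist, independently of $\tri$. Each choice below is made once for each configuration.

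\smallskip\noindent
\textbf{Step 1: a product structure.}
Write each $0$-handle as $B^3\times[0,1]$, with feet $D_i\times[0,1]$ for five disjoint discs $D_i\subset\partial B^3$. The part of its boundary outside the feet and $B^3\times\{1\}$ is a regular neighbourhood of a tree joining the feet. By general position we can push the bands off this part and into $B^3\times\{1\}$.

Each $1$-handle identifies two feet by a homeomorphism of $3$-balls, which is isotopic to a product map. The isotopy changes the four bands by a framed braid, which we place in $D_i\times\{1\}$ times the core of the handle. It follows that the $0$- and $1$-handles together form $V\times[0,1]$, where $V$ is an orientable $3$-dimensional handlebody with spine $\Gamma$. The framed attaching link $\Lambda$ lies in $V\times\{1\}$. It meets each ball and each tube of $V$ in one of finitely many framed tangles.

\smallskip\noindent
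\textbf{Step 2: the diagram.}
Embed $V$ in $S^3$ as a neighbourhood of the drawing of $\Gamma$, resolving crossings arbitrarily. Each node and each arc of $\Gamma$ contributes a bounded number of crossings and half twists to the projection of $\Lambda$. Each crossing of $\Gamma$ contributes $16$ crossings. The components of $\Lambda$ are annuli, so the half twists on each of them combine into full twists, which we draw as curls.

Now choose a spanning tree of $\Gamma$, and put a small dotted meridian around each of the $5f/2-(f-1)=3f/2+1$ tubes outside it. The resulting diagram has size $O(f+x)$.

\smallskip\noindent
\textbf{Step 3: identification.}
The dotted circles describe a $0$-handle with $1$-handles whose feet lie on the two sides of the spanning discs. Call this manifold $W$. Cutting $V$ along these discs leaves a $3$-ball $V_0$ in the boundary of the $0$-handle, and $V_0$ touches each foot in a disc. We can therefore identify the $0$-handle with $V_0\times[0,1]$, in such a way that $V_0$ is $V_0\times\{1\}$ and the feet are products. Regluing gives $(W,V)\cong(V\times[0,1],V\times\{1\})$. Hence the diagram describes the handles of $M$ of index at most two.
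\end{proof}

\section{The triangulations $\Efamily(n,g;p_1,\dots,p_k)$ and $\Kfamily(j)$}
\label{sec:families}

We use two kinds of units: a few fixed blocks, and a unit with two pentachora which is repeated to form long chains.

\paragraph*{Blocks.}
Let $W$ be a $4$-manifold whose boundary components are parametrised by $T^3$. Then $W$ has a triangulation that restricts to $\torus$ on each of them. Indeed, the second barycentric subdivision $\torus''$ is a simplicial complex, and it extends to a piecewise smooth triangulation of $W$ \cite[Theorem 10.6]{Munkres}. To this we attach collars $T^3\times[0,1]$ carrying $\torus''$ at one end and $\torus$ at the other. Such a collar is triangulated by coning each prism $\sigma\times[0,1]$, for $\sigma$ a face of $\torus$, from an interior point, in order of increasing dimension.

Fix such a triangulation for each manifold in \Cref{tab:blocks}. The first four are torus fibrations. On their boundaries, the first two coordinates of $T^3$ run along the fibre and the third runs along the boundary of the base. An \emph{outgoing} boundary circle is oriented as the boundary of the base, and an \emph{incoming} one is oriented the opposite way.

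\begin{table}[ht]
\centering
\begin{tabular}{|c|l|l|}
\hline
Block & Manifold & Boundary \\ \hline\hline
$\mathcal{D}$ & $T^2\times D^2$ & one outgoing \\ \hline
$\mathcal{P}$ & $T^2\times{}$(pair of pants) & one incoming, two outgoing \\ \hline
$\mathcal{G}$ & $T^2\times{}$(one-holed torus) & one incoming \\ \hline
$\mathcal{Y}$ & $E(1)$ minus a fibre neighbourhood & one incoming \\ \hline
$\mathcal{N}$ & $D^2\times T^2$ & one component, with meridian $e_1$ \\ \hline
\end{tabular}
\caption{The five blocks.}
\label{tab:blocks}
\end{table}

\paragraph*{The flip unit.}
Take two pentachora $uu'vv'w$ and $uu'vv'w'$, glued along $uu'vv'$. They form a $4$-ball with eight boundary tetrahedra. Consider the octahedron with opposite pairs $\{u,u'\}$, $\{v,v'\}$ and $\{w,w'\}$. The four boundary tetrahedra containing $uu'$ subdivide it around $uu'$, and the other four subdivide it around $vv'$. To \emph{layer} a flip onto a boundary torus, we glue the first four tetrahedra to the four on which the flip acts. The other four take their place in the boundary.

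\paragraph*{Tails.}
Let $A=E_1\cdots E_t$ be a product of elementary matrices and their inverses, and suppose that a boundary component is triangulated as $\torus$. By \Cref{lem:twoflips}, we can layer $2t$ flips onto it so as to pass through
\[
\torus,\quad\torus(E_1),\quad\torus(E_1E_2),\quad\dots,\quad\torus(A).
\]
We then glue on a copy of $\mathcal{N}$ by the linear map $A$, which is an isomorphism from $\torus$ to $\torus(A)$. We call this \emph{attaching the tail of $A$}. Apart from $\mathcal{N}$, it uses $4t$ pentachora.

\paragraph*{The two families.}
To build $\Efamily(n,g;p_1,\dots,p_k)$, start with $\mathcal{D}$ and attach a chain of $n+g+k-1$ copies of $\mathcal{P}$. Each gluing joins an incoming boundary to an outgoing one by the identity. This leaves $n+g+k$ outgoing boundaries. Close $n$ of them with $\mathcal{Y}$ and $g$ of them with $\mathcal{G}$. To the remaining ones, attach the tails of $A_{p_1},\dots,A_{p_k}$.

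For the second family, fix $M$ and $T$ as in \Cref{thm:FS}. Let $U\cup\gamma$ be the Whitehead link, and put
\[
W_M=(M\setminus\nu T)\cup\bigl(S^1\times(S^3\setminus\nu(U\cup\gamma))\bigr),
\]
where the longitude of $U$ is glued to the meridian of $T$. Parametrise $\partial W_M=S^1\times\partial\nu\gamma$ so that the three coordinate directions are the meridian of $\gamma$, the factor $S^1$, and the longitude of $\gamma$. Triangulate $W_M$ as a block. For $j\ge1$, let $\Kfamily(j)$ be the result of attaching the tail of $A'_j$.

\begin{lemma}
\label{lem:size}
There are a universal constant $C_1$ and a constant $C_M$, depending on $M$ and $T$, such that:
\begin{enumerate}[label=(\alph*)]
\item $\Efamily(n,g;p_1,\dots,p_k)$ has at most $C_1(n+g+k)+9\log_2P$ pentachora;
\item $\Kfamily(j)$ has at most $C_M+16\log_2j$ pentachora;
\item if $f$ is the number of pentachora, the dual graph can be drawn with at most $C_1f$ crossings in case (a), and at most $C_Mf$ crossings in case (b).
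\end{enumerate}
\end{lemma}

\begin{proof}
The first family uses $2(n+g+k)$ blocks and the second uses two. So (a) and (b) follow from \Cref{lem:words}.

For (c), observe that the blocks and flip units are arranged in a tree. Draw this tree in the plane, and draw the nodes of each unit in a small disc around the corresponding vertex. Each edge of the tree stands for a copy of $T^3$ with six tetrahedra, so six arcs of the dual graph run along it. We draw them in parallel. The two arcs whose tetrahedra are not involved in a flip simply pass through its disc. All crossings now lie in the discs, and each disc needs only a bounded number of them.
\end{proof}

\section{Identifying the PL Types of $\Efamily(n,g;p_1,\dots,p_k)$ and $\Kfamily(j)$}
\label{sec:types}

Let $J_j$ be the twist knot obtained from $U$ by $1/j$ surgery on $\gamma$. Its Alexander polynomial is
\begin{equation}
\label{eq:alexander}
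\Delta_{J_j}(t)=1+\varepsilon j\,(t-2+t^{-1}),
\end{equation}
where the sign $\varepsilon$ depends only on the choice of Whitehead link.

\begin{theorem}
\label{thm:types}
The following PL-homeomorphisms hold:
\begin{enumerate}[label=(\Roman*)]
\item $\Efamily(n,g;p_1,\dots,p_k)\cong E(n,g;p_1,\dots,p_k)$;
\item $\Kfamily(j)\cong M_{J_j}$ for all $j\ge1$.
\end{enumerate}
\end{theorem}

As in \cite{ST}, one local statement covers chains of every length.

\begin{lemma}
\label{lem:layer}
Let $W$ be a triangulated $4$-manifold with a boundary component $T^3$ that is triangulated as $\torus(b)$. Let $W'$ be obtained by layering the flip from $\torus(b)$ to $\torus(b')$. Then there is a PL-homeomorphism $W'\to W$ that is the identity outside a collar of this component, and that restricts to the identity of $T^3$ on the new boundary.
\end{lemma}

\begin{proof}
The four tetrahedra of the flip are distinct, so the interior of the octahedron $O$ embeds in $T^3$. Let $h\colon O\to[0,1]$ be the cone function with value $1$ at the centre and $0$ on $\partial O$. Extended by zero, it defines a PL function on $T^3$.

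The pyramid $\{(x,t):x\in O,\ 0\le t\le h(x)\}$ and the flip unit are both PL $4$-balls. The boundary of each consists of two copies of $O$ glued along $\partial O$. The resulting identification of their boundaries extends to the balls by coning. Hence layering replaces a collar $T^3\times[-1,0]$ by the region $\{(x,t):-1\le t\le h(x)\}$.

Choose a simplicial triangulation of $T^3$ on whose simplices $h$ is linear. It divides both regions into prisms, and the two cell complexes are isomorphic. This gives a PL-homeomorphism between them that fixes the level $t=-1$ and sends $(x,h(x))$ to $(x,0)$.
\end{proof}

\begin{proof}[Proof of \Cref{thm:types}]
By induction on the number of flips, \Cref{lem:layer} shows that attaching the tail of $A$ has the same effect as gluing in $D^2\times T^2$ by the linear map $A$. The meridian is glued to the class $Ae_1$.

For (I), the blocks $\mathcal{D}$ and $\mathcal{P}$ form the product of $T^2$ with a sphere with $n+g+k$ holes. Adding the copies of $\mathcal{G}$ and $\mathcal{Y}$ gives the fibre sum in \Cref{thm:facts}(a), with neighbourhoods of $k$ regular fibres removed. The third coordinate of $A_{p_i}e_1$ is $p_i$, so the $i$th tail performs a logarithmic transformation of multiplicity $p_i$. \Cref{thm:facts}(a) now gives the claim, whatever the first two coordinates are.

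For (II), the meridian is glued to $(1,0,j)$. A filling by $D^2\times T^2$ is determined by this class, so it is the product of $S^1$ with the $1/j$ filling on $\gamma$. Since $U$ and $\gamma$ have linking number zero, the longitude of $U$ becomes the longitude of $J_j$. The result is $M_{J_j}$.
\end{proof}

\section{Lower Bounds}
\label{sec:lower}

Throughout this section we fix a Kirby diagram of size $m$ of a closed $4$-manifold $X$. We let $\mu\ge1$ be an upper bound for the absolute values of all minors of its incidence matrix $I$. The plan is to show that a small diagram forces the existence of surfaces of small genus, and then to apply the adjunction inequality to them.

\begin{lemma}
\label{lem:linear}
The torsion subgroup of $H_1(X;\ZZ)$ has order at most $\mu$. Moreover, $H_2(X;\QQ)$ is spanned by the classes of integer vectors $a\in\ker I$ with $\|a\|_\infty\le\mu$.
\end{lemma}

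\begin{proof}
Let $r$ be the rank of $I$. The order of the torsion subgroup of the cokernel is the greatest common divisor of the $r\times r$ minors. By Cramer's rule, the rational kernel is spanned by vectors whose non-zero entries are such minors, up to sign.
\end{proof}

\begin{lemma}
\label{lem:surface}
Let $a\in\ker I$ be a non-zero integer vector with $\|a\|_\infty\le H$. Then its class is represented by a smoothly embedded, closed, connected, oriented surface $\Sigma$ of positive genus with $-\chi(\Sigma)\le6mH^2$.
\end{lemma}

\begin{proof}
Replace the $i$th undotted component by $|a_i|$ parallel copies in the blackboard framing, oriented according to the sign of $a_i$. The resulting link $\Lambda_a$ has at most $mH$ components and at most $mH^2$ crossings. It has at most $mH$ further crossings with the dotted circles.

Apply Seifert's algorithm to $\Lambda_a$, ignoring the dotted circles. This gives a surface $S$ with $-\chi(S)\le mH^2$ and at most $mH$ components. We realise each Seifert disc as a vertical wall hanging down from its Seifert circle, closed off by a horizontal floor. The floors lie below the whole diagram, with those of outer circles deeper than those of inner ones. A dotted circle then meets $S$ only where it passes under $\Lambda_a$, and once at each such place. So there are at most $mH$ intersection points.

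Since $Ia=0$, the signs of the intersection points on each dotted circle sum to zero. Remove them in adjacent pairs of opposite sign, by adding nested tubes along the circle. This increases $-\chi$ by at most $mH$. The surface now lies in the boundary of the union of the $0$- and $1$-handles.

Push its interior inside, and cap its boundary with parallel copies of the cores of the $2$-handles. We obtain a closed embedded surface representing $a$. Join its components with at most $mH$ tubes, and add one trivial handle to make the genus positive. Then $-\chi\le mH^2+3mH+2\le6mH^2$.
\end{proof}

\begin{proposition}
\label{prop:lower}
Let $X=E(n,g;p_1,\dots,p_k)$ be non-rational. Then $P\le10^{26}m^{21}\mu^{43}$. If $b^+(X)>1$, then also $L\le42m\mu^2$.
\end{proposition}

\begin{proof}
\Cref{thm:facts}(b) and \Cref{lem:linear} give $P\le L\mu$, so it suffices to bound $L$. If $\delta=0$, then $L\le2$ and we are done. So assume $\delta\ge1/6$.

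By \Cref{thm:facts}(c), every intersection number $F\cdot\Sigma$ is divisible by $L$. Therefore
\begin{equation}
\label{eq:divisible}
F\cdot\Sigma\ne0\quad\Longrightarrow\quad|K\cdot\Sigma|\ge L/6 .
\end{equation}
Note that $F\cdot\omega>0$ for a K\"ahler class $\omega$, so $F$ is non-zero over $\QQ$.

\smallskip\noindent
\textbf{Case 1: $b^+(X)>1$.}
By \Cref{lem:linear}, there is $a\in\ker I$ with $\|a\|_\infty\le\mu$ and $F\cdot a\ne0$. Let $\Sigma$ be the surface given by \Cref{lem:surface}. Then \eqref{eq:divisible}, \Cref{thm:adjunction}(a) and \eqref{eq:intersection} yield
\[
L/6\le|K\cdot\Sigma|\le-\chi(\Sigma)-\Sigma\cdot\Sigma\le7m\mu^2 .
\]

\smallskip\noindent
\textbf{Case 2: $b^+(X)=1$.}
Here $n=1$ and $g=0$, so $\beta_2=10$. We first find a small class of positive square. By \Cref{lem:linear}, choose $a_1,\dots,a_{10}\in\ker I$ with $\|a_i\|_\infty\le\mu$ whose classes form a basis of $H_2(X;\QQ)$. Their Gram matrix $G$ is integral and non-singular. By \eqref{eq:intersection}, its operator norm is at most $R=10m\mu^2$. As $|\det G|\ge1$, its positive eigenvalue $\lambda$ is at least $R^{-9}$.

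Let $v$ be a unit eigenvector for $\lambda$, put $\tau=8R^{10}$, and round $\tau v$ to the nearest integer vector $y$. The rounding error has length less than $2$, so
\[
y^{\mathsf T}Gy\ge\tau\lambda(\tau-4)-4R\ge8R-4R>0 .
\]
Hence $a=\sum_iy_ia_i$ has positive square, and $\|a\|_\infty\le H:=90R^{10}\mu$.

Let $\Sigma$ be the surface given by \Cref{lem:surface}. The intersection form is Lorentzian, so $\omega\cdot\Sigma\ne0$, and we orient $\Sigma$ to make this number positive. Then $\Sigma$ lies in the open forward cone, and $F$ is a non-zero vector in its closure. It follows that $F\cdot\Sigma>0$, and so $K\cdot\Sigma>0$. Now \eqref{eq:divisible} and \Cref{thm:adjunction}(b) give
\[
L\le6\,K\cdot\Sigma\le36mH^2\le10^{26}m^{21}\mu^{42}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of \Cref{thm:elliptic}]
We have $n+g\le\beta_2(X)$ and $k\le\log_2P$. So \Cref{thm:types} and \Cref{lem:size}(a) give $c(X)=O(N)$ and $c(X_p)\le9\log_2p+O(1)$. \Cref{lem:size}(c) and \Cref{lem:kirby} then give $\kappa(X)=O(N)$.

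For the lower bounds, recall that the absolute value of a determinant is at most the product of the $\ell^1$-norms of its rows. Consider first a diagram of size $m=\kappa(X)$. The $\ell^1$-norms of the rows of $I$ are integers with sum at most $m$, so we may take $\mu=2^m$. \Cref{prop:lower} gives $\log_2P=O(m)$. Also $\beta_2(X)\le m$, and hence $N=O(\kappa(X))$.

Now consider a triangulation with $f=c(X)$ pentachora. Its dual graph can be drawn with $O(f^2)$ crossings, so \Cref{lem:kirby} gives a diagram of size $m=O(f^2)$. Its incidence matrix has $3f/2+1$ rows, each of $\ell^1$-norm at most $4$. We may therefore take $\mu=4\cdot8^f$. \Cref{prop:lower} gives $\log_2P=O(f)$. Also $\beta_2(X)\le10f$, and hence $N=O(c(X))$.

Finally, for $X=X_p$ we have $b^+=3$ and $L=p$. The second bound in \Cref{prop:lower} becomes $p=O(f^2\,64^f)$, which gives $f\ge(\frac16-o(1))\log_2p$.
\end{proof}

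\section{Counting Smooth Structures}
\label{sec:count}

\begin{proof}[Proof of \Cref{thm:count}]
The upper bounds are \Cref{lem:diagrams}. For the lower bounds, it suffices to find manifolds $M_1,M_2,\dots$, all homeomorphic to $M$, with the following two properties:
\begin{enumerate}[label=(\roman*)]
\item both $c(M_j)$ and $\kappa(M_j)$ are $O(1+\log j)$;
\item $M_1,\dots,M_r$ represent at least $r/2-O(1)$ diffeomorphism types.
\end{enumerate}
Indeed, by (i) there is $\eta>0$ such that, for large $m$, every $M_j$ with $j\le2^{\eta m}$ has $c\le m$ and $\kappa\le m$.

For $M=\CP^2\#9\overline{\CP^2}$, take $M_j=E(1,0;2,2j+1)$. Property (i) follows from \Cref{thm:elliptic}, and (ii) from \Cref{thm:distinct}.

Now let $M$ be as in \Cref{thm:FS}, with $\SW_M\ne0$, and take $M_j=M_{J_j}$. Property (i) follows from \Cref{thm:types} together with \Cref{lem:size,lem:kirby}. By \Cref{thm:FS} and \eqref{eq:alexander},
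\[
\SW_{M_j}=\SW_M+\varepsilon j\,\SW_M\cdot(t-2+t^{-1}).
\]
The complement of $T$ is simply connected, so $[T]\ne0$. The group ring of the free abelian group $H_2(M;\ZZ)$ has no zero divisors. Hence the coefficient of $j$ above is non-zero. It follows that the largest absolute value of a coefficient of $\SW_{M_j}$ is strictly increasing for large $j$. This number is invariant under orientation-preserving diffeomorphisms. Forgetting orientations at most halves the count, which proves (ii).

For the K3 surface, \Cref{thm:elliptic} gives $c(X_p)\le m$ for all $p\le2^{m/9-O(1)}$. By \Cref{thm:distinct}, the odd values of $p$ give distinct smooth structures.
\end{proof}

In the diagrams of \Cref{lem:kirby}, every dotted component is a small circle around four strands. Replacing each by two adjacent discs gives a diagram whose number of discs, strands and crossings is at most a constant multiple of the original size. The exponential lower bound therefore also holds for the measure used in \cite{Auckly}.

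\end{document}
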